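\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wid}{width}

\title{Liouville quantum gravity metrics have conformal\\ dimension two and do not attain it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
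\maketitle

\begin{abstract}
\noindent For every $\gamma\in(0,2]$ we prove that, almost surely, a real number $p$ is the Hausdorff dimension of a quasisymmetric image of a $\gamma$-Liouville quantum gravity surface if and only if $p>2$. The image can be chosen inside Hilbert space. Thus the conformal dimension is $2$, as conjectured for $\gamma<2$ by Miller and Tian \cite{mt}, who proved this for the Brownian map. That the conformal dimension is not attained is new even for the Brownian map. The upper bound comes from a quasisymmetric change of metric that undoes the KPZ relation up to an arbitrarily small error.
\end{abstract}

\section{Introduction}

\emph{Liouville quantum gravity} (LQG) with parameter $\gamma\in(0,2]$ is the random geometry obtained by weighting the area element of a planar domain $D$ by $e^{\gamma h}$, where $h$ is a \emph{Gaussian free field} (GFF). Although $h$ is only a distribution, this geometry has a well-defined distance function $\fd_h$. It was constructed in \cite{ms} for $\gamma=\sqrt{8/3}$, in \cite{dddf,dfgps,gm} for $\gamma<2$ and in \cite{dg_unique} for $\gamma=2$. For $\gamma=\sqrt{8/3}$ the \emph{quantum sphere} is isometric to the \emph{Brownian map}, the scaling limit of uniform random quadrangulations \cite{legall,miermont,ms}.

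The metric $\fd_h$ induces the usual topology (see \cite{dg_crit} for $\gamma=2$), but it changes Hausdorff dimensions. For $\gamma<2$ and a deterministic Borel set $X$ of Euclidean dimension $\dim X$, the \emph{KPZ relation} \cite[Thm~1.4]{gp} states that almost surely
\begin{equation}\label{eq:kpz}
\dim(X,\fd_h)=\xi^{-1}\Big(Q-\sqrt{Q^2-2\dim X}\Big),\qquad Q=\frac2\gamma+\frac\gamma2,
\end{equation}
where $\xi=\xi(\gamma)>0$. The Brownian map, for example, has dimension $4$.

One can ask how much of this roughness can be removed by a \emph{quasisymmetric} map, the analogue for metric spaces of a quasiconformal map. The first answers were negative. Troscheit \cite{troscheit} showed that the Brownian map has no quasisymmetric embedding into $\R^n$, or into any doubling space, and Hughes \cite{hughes} proved the same for $\gamma$-LQG for all $\gamma\in(0,2]$. In both papers the obstruction is the presence of stars with arbitrarily many arms of comparable length.

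If arbitrary target spaces are allowed, the relevant invariant is Pansu's \emph{conformal dimension} \cite{pansu}, the infimum of the Hausdorff dimensions of all quasisymmetric images. The two basic problems are to compute it and to decide whether it is attained. Miller and Tian \cite{mt} proved that the Brownian map has conformal dimension $2$; see also \cite{mt_tree} for the continuum random tree and \cite{mt_rigid} for quasisymmetric rigidity. Their proof uses the exact description of metric balls that is available for $\gamma=\sqrt{8/3}$. They conjectured that the $\gamma$-LQG sphere has conformal dimension $2$ for all $\gamma\in(0,2)$.

We prove this conjecture, include the critical case, and settle the attainment problem. Our notion of LQG surface (Definition~\ref{def:surface}) covers the usual variants of the GFF on a domain, as well as quantum spheres and cones, and hence the Brownian map.

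\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2]$ and let $(D,\fd_h)$ be a $\gamma$-LQG surface. Almost surely, the following are equivalent for every $p\in\R$:
\begin{enumerate}[(i)]
\item $(D,\fd_h)$ has a quasisymmetric image of Hausdorff dimension $p$;
\item $(D,\fd_h)$ has a quasisymmetric embedding into Hilbert space whose image has Hausdorff dimension $p$;
\item $p>2$.
\end{enumerate}
In particular, the conformal dimension of $(D,\fd_h)$ equals $2$ and is not attained.
\end{theorem}

Each direction follows from a stronger statement. The first says that one change of metric nearly undoes \eqref{eq:kpz}, whatever the set $X$.

\begin{theorem}\label{thm:upper}
In the setting of Theorem~\ref{thm:main}, let $\ve\in(0,1)$. There is a metric $\fd'$ on $D$, obtained from $\fd_h$ by a deterministic rule, such that the identity $(D,\fd_h)\to(D,\fd')$ is $\Psi$-quasisymmetric with $\Psi$ depending only on $\gamma$ and $\ve$, and such that for every deterministic set $X\subseteq D$,
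\[
|\dim(X,\fd')-\dim X|\le\ve\quad\text{almost surely.}
\]
\end{theorem}

The second gives a gap above $2$ that depends only on the distortion allowed.

\begin{theorem}\label{thm:lower}
In the setting of Theorem~\ref{thm:main}, there are deterministic constants $\delta(\gamma,\Psi)>0$ such that almost surely, for every $\Psi$, every $\Psi$-quasisymmetric image of every non-empty open subset of $(D,\fd_h)$ has Hausdorff dimension at least $2+\delta(\gamma,\Psi)$.
\end{theorem}

For Theorem~\ref{thm:upper} we follow Carrasco Piaggio \cite{carrasco} and Miller and Tian \cite{mt} in building the new metric from a product of \emph{admissible weights}, one for each scale. From \cite{mt} we also take the idea of using a ratio of Euclidean sizes as the weight, of ignoring the holes of a metric ball, and of setting the weight to $1$ in bad places. Our version of this construction is self-contained and works in any planar length space. The main new ingredient is a proof that, around \emph{every} point, all but a small proportion of the LQG scales are realized by a well-behaved Euclidean annulus. To obtain it we remove the drift from the circle average process and run it from small scales to large ones. The only property of $Q$ that this uses is $Q\ge2$, so $\gamma=2$ needs no separate treatment. As in \cite{dg_crit}, we exploit the fact that a Brownian motion below a barrier spends little time near it.

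Theorem~\ref{thm:lower} turns the stars of \cite{troscheit,hughes} into a gain of Hausdorff dimension. Stars with $N$ arms are rare, and a quasisymmetric map might be expected to make them negligible. A length--area argument, repeated over many scales, shows that it cannot: in any image, the squared diameters of such stars add up to an amount that does not depend on $N$. Replacing each star by its $N$ arms then increases the sum by a large factor, and a percolation argument allows us to iterate. In dimension one, branching at all scales is known to prevent attainment \cite{bt,azzam}.

\section{Preliminaries}

\subsection{Quasisymmetric maps and Nagata dimension}

Let $\Psi$ be an increasing homeomorphism of $(0,\infty)$. An injection $F\colon(X,d)\to(Y,d')$ is \textbf{$\Psi$-quasisymmetric} if
\[
\frac{d'(F(x),F(y))}{d'(F(x),F(z))}\le\Psi\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z$. Enlarging $\Psi$, we always assume $\Psi(1)\ge1$. Compositions and inverses of quasisymmetric maps are quasisymmetric \cite[Ch.~10]{heinonen}. Two metrics $d,d'$ on $X$ are \textbf{quasisymmetrically equivalent} if the identity $(X,d)\to(X,d')$ is $\Psi$-quasisymmetric for some $\Psi$. In that case, for distinct points $u,v$ of a bounded set $E$, the definition gives
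\begin{equation}\label{eq:diam}
\diam(E;d')\le2\,\Psi\left(\frac{\diam(E;d)}{d(u,v)}\right)d'(u,v).
\end{equation}
For $\theta\in(0,1)$ the metric $d^\theta$ is quasisymmetrically equivalent to $d$, and $\dim(X,d^\theta)=\dim(X,d)/\theta$.

An \emph{$s$-chain} is a finite sequence whose consecutive points are at distance at most $s$. A metric space has \textbf{Nagata dimension at most two}, with constant $c$, if for each $s>0$ its points can be given three colours so that every monochromatic $s$-chain has diameter at most $cs$ (see \cite[Prop.~2.5]{ls} for equivalent forms). Up to the value of $c$, this property is a quasisymmetric invariant \cite[Thm~1.2]{ls}. It holds, with a universal constant, for every geodesic space that admits a continuous injection into the plane \cite{jl}.

\subsection{Gaussian free field}

Let $\mathsf H$ be the Hilbert space of functions on $\CC$, modulo constants, with finite Dirichlet norm $\|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2$. The \textbf{whole-plane GFF} $h$ is the standard Gaussian field associated with $\mathsf H$. Modulo additive constant, its law is invariant under translations and dilations, and is equivalent to the law of $h+f$ for each $f\in C_c^\infty(\CC)$. The circle averages $h_r(z)$ have a jointly continuous version, and we fix the constant by $h_1(0)=0$. For fixed $z$, the process $t\mapsto h_{e^{-t}}(z)-h_1(z)$ is a two-sided standard Brownian motion \cite[\S3.1]{ds}. It is independent of the \textbf{lateral part} $h-h_{|\cdot-z|}(z)$ \cite[\S4.1]{dms}.

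All the other independence that we need comes from the next lemma, which is in the spirit of the checkerboard estimates of \cite{grs}.

\begin{lemma}\label{lem:dec}
Let $U$ be a disc or a round annulus and let $J\in\N$. There is $\lambda=\lambda(U,J)\ge1$ with the following property. Let $U_1,\dots,U_n$ be translated dilates of $U$, with no point in more than $J$ of them, and let $F_i\ge0$ be determined by $h|_{U_i}$ modulo additive constant. Then
\[
\E\prod_iF_i\le\prod_i\big(\E F_i^\lambda\big)^{1/\lambda}.
\]
\end{lemma}

\begin{proof}
The field $h|_{U_i}$ modulo constants generates the same $\sigma$-algebra as the variables $(h,f)_\nabla$, $f\in\mathsf H_i$, where $\mathsf H_i$ is the orthogonal complement of the functions that are constant on $U_i$. Let $P_i$ be the projection onto $\mathsf H_i$, and let $f\in\mathsf H$. By the Poincar\'e inequality, Sobolev extension and scale invariance, there is $g\in\mathsf H$ with $f-g$ constant on $U_i$ and $\|g\|_\nabla^2\le C(U)\int_{U_i}|\nabla f|^2$. Since $P_if=P_ig$, we get $\sum_i\|P_if\|_\nabla^2\le\lambda\|f\|_\nabla^2$ for some $\lambda(U,J)\ge1$.

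Let $X_i$ be the standard Gaussian vector obtained by pairing $h$ with finitely many elements of an orthonormal basis of $\mathsf H_i$. The last inequality implies that the covariance matrix of $(X_1,\dots,X_n)$ is at most $\lambda$ times the identity. Under this condition, the Gaussian Brascamp--Lieb inequality \cite[Thm~1(i)]{cdp} states that $\E\prod_if_i(X_i)\le\prod_i(\E f_i(X_i)^\lambda)^{1/\lambda}$ for all measurable $f_i\ge0$. For bounded $F_i$, apply it to $\E[F_i\mid X_i]$ and use martingale convergence. The general case follows by monotone convergence.
\end{proof}

\subsection{Liouville quantum gravity metrics}

For a length metric $d$, let $d(\cdot,\cdot;U)$ be the \emph{internal metric} on $U$, defined using paths in $U$. For continuous $f$, let $e^f\cdot d$ be the length metric in which $d$-length is weighted by $e^f$. For each $\gamma\in(0,2]$ there is $\xi>0$ such that the \textbf{$\gamma$-LQG metric} has the following properties whenever $h$ is a whole-plane GFF plus a possibly random continuous function \cite{gm,dg_unique,dg_crit}.
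\begin{description}
\item[Length space] Almost surely, $\fd_h$ is a length metric inducing the Euclidean topology.
\item[Locality] For each deterministic open $U$, the metric $\fd_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item[Weyl scaling] Almost surely, $\fd_{h+f}=e^{\xi f}\cdot\fd_h$ for all continuous $f$.
\item[Affine coordinate change] For fixed $r>0$ and $z\in\CC$, almost surely $\fd_h(r\cdot+z,r\cdot+z)=\fd_{h(r\cdot+z)+Q\log r}$.
\end{description}
Thus an event that concerns only ratios of internal distances in $U$ is determined by $h|_U$ modulo additive constant. For the whole-plane GFF its probability is unchanged if the configuration is translated or dilated. Note also that a compact subset of a connected open set $U$ has finite diameter for $\fd_h(\cdot,\cdot;U)$.

We use two estimates for the whole-plane GFF. First, if $K_1,K_2$ are disjoint non-degenerate continua in a connected open set $U$, then
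\begin{equation}\label{eq:moments}
\fd_h(K_1,K_2;U)\text{ and }1/\fd_h(K_1,K_2)\text{ have finite moments of all positive orders;}
\end{equation}
see \cite[Prop.~3.1]{dfgps}, \cite[Prop.~1.8]{pfeffer} and \cite[Lemma~2.1]{dg_crit}. Second, there is $\chi=\chi(\gamma)>0$ such that the identity from $(\CC,\fd_h)$ to the Euclidean plane is almost surely locally $\chi$-H\"older \cite[Prop.~1.10]{pfeffer}.

\begin{definition}\label{def:surface}
A \textbf{planar length space} is a domain $D$ in the Riemann sphere, possibly the whole sphere, with a length metric inducing the usual topology. A \textbf{$\gamma$-LQG surface} is a random planar length space $(D,\fd_h)$, with $D$ deterministic, such that every point of $D$ outside a deterministic finite set has a deterministic neighbourhood $U\subseteq\CC$ with the following property. The law of $h|_U$ is absolutely continuous with respect to that of the restriction of a whole-plane GFF plus a continuous function, and $\fd_h(\cdot,\cdot;U)$ is the metric given by locality.
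\end{definition}

Given any almost sure event for the whole-plane GFF, it follows that almost surely each point outside the finite set has a neighbourhood on which $\fd_h$ coincides with $e^{\xi f}\cdot\fd_{h'}$, for some continuous $f$ and some field $h'$ in that event. This is how we will reduce to the whole-plane case.

\subsection{Notation}

We write $B(z,r)$ for an open Euclidean disc and $\A_{r,R}(z)=B(z,R)\setminus\overline B(z,r)$. For a disc $B$ of radius $\rad B$, the concentric disc of radius $c\rad B$ is denoted by $cB$. A compact set $\Gamma\subset\CC$ \textbf{surrounds} a set $E$ if $E$ is disjoint from the unbounded component of $\CC\setminus\Gamma$. In that case $E$ lies in the convex hull of $\Gamma$. Constants $c,C>0$ may change from line to line.

\section{Deforming length spaces}

This section is deterministic. Fix $L\ge1000$ and $\eta\in(0,1/2)$, and set
\[
s_k=L^{-k},\qquad M=600+\log(1/\eta).
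\]

\begin{definition}
Let $(X,d)$ be a length space. Functions $\varphi_k\colon X\to[0,1]$, $k\ge1$, are \textbf{admissible} if $\sum_i\sup_{P_i}\varphi_k\ge1$ whenever a path whose endpoints are at distance at least $s_{k-1}$ is divided into finitely many subpaths $P_i$ of length at most $600s_k$.
\end{definition}

The following is a version of the constructions in \cite{carrasco,mt}. We give a direct proof, which needs no compactness or doubling assumption.

\begin{proposition}\label{prop:deform}
Given admissible $\varphi_k$, there are functions $\rho_k\colon X\to[\eta,1/2]$ with
\begin{equation}\label{eq:rho}
\tfrac12\varphi_k(x)\le\rho_k(x)\le\max\Big\{\eta,\ \tfrac12\sup_{d(x,y)<Ms_k}\varphi_k(y)\Big\},
\end{equation}
and a metric $d'$ such that, with $\pi_n=\rho_1\cdots\rho_n$ and $\pi_0=1$,
\begin{equation}\label{eq:dprime}
d'(x,y)\le\pi_n(x)\ \text{ if }d(x,y)\le s_n,\qquad d'(x,y)\ge e^{-7}\pi_n(x)\ \text{ if }d(x,y)\ge s_n.
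\end{equation}
The metric $d'$ is quasisymmetrically equivalent to $d$, with $\Psi$ depending only on $L$ and $\eta$.
\end{proposition}

\begin{proof}
Set
\[
\rho_k(x)=\max\Big\{\eta,\ \tfrac12\sup_{y\in X}\varphi_k(y)\exp\big(-(d(x,y)/s_k-600)_+\big)\Big\}.
\]
Then \eqref{eq:rho} holds and $\log\rho_k$ is $1/s_k$-Lipschitz. Hence $\log\pi_n$ is $2/s_n$-Lipschitz, and $\pi_n$ changes by a factor of at most $e^2$ over distance $s_n$.

Let $d_n=(\pi_n/s_n)\cdot d$, so that $d_0=d$. A rectifiable path whose endpoints are at distance $s_{n-1}$ can be cut into pieces with lengths in $[300s_n,600s_n]$. On each piece $\rho_n$ is at least half the supremum of $\varphi_n$ over that piece. By admissibility, the integral of $\rho_n$ along the path is at least $150s_n\ge e^5s_n$. Stopping a path from $u$ when it first reaches distance $s_{n-1}$ gives the first of the bounds
\begin{equation}\label{eq:dn}
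d_n(u,v)\ge e^3\pi_{n-1}(u)\ \text{ if }d(u,v)\ge s_{n-1},\qquad d_n(u,v)\le e^2\pi_n(u)\ \text{ if }d(u,v)\le s_n.
\end{equation}
The second follows by using nearly shortest paths. On any rectifiable path from $y$ to $x$, we can mark successive points $y=u_0,\dots,u_J$ with $d(u_i,u_{i+1})=s_{n-1}$ and $d(u_J,x)<s_{n-1}$. By \eqref{eq:dn}, $d_{n-1}(u_i,u_{i+1})\le d_n(u_i,u_{i+1})$, and therefore
\begin{equation}\label{eq:coarse}
d_{n-1}(y,x)\le d_n(y,x)+e^2\pi_{n-1}(x).
\end{equation}

Let $\mathcal F$ be the set of functions $g\colon X\to\R$ such that $|g(x)-g(y)|\le\pi_k(x)$ whenever $k\ge0$ and $d(x,y)\le s_k$. Define
\[
d'(x,y)=\sup_{g\in\mathcal F}|g(x)-g(y)|.
\]
The upper bound in \eqref{eq:dprime} is immediate, and subdividing paths gives $d'\le d+1$.

To produce elements of $\mathcal F$, start from an index $j$ and a function $g_j\ge0$ that is $1$-Lipschitz for $d_j$. For $k>j$ set $g_k(x)=\inf_y\{g_{k-1}(y)+d_k(y,x)\}$. Then $g_k\ge0$ is $1$-Lipschitz for $d_k$, and $0\le g_{k-1}-g_k\le e^2\pi_{k-1}$ by \eqref{eq:coarse}. So $g_k$ decreases to a limit $g\ge0$, with $g_k-g\le2e^2\pi_k$. Together with \eqref{eq:dn}, this gives
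\begin{equation}\label{eq:osc}
|g(x)-g(y)|\le(e^2+2e^4)\pi_k(x)\le e^5\pi_k(x)\quad\text{if }k\ge j\text{ and }d(x,y)\le s_k.
\end{equation}

Fix $x_0$ and $n\ge0$. Take $j=n+1$ and $g_j=(e^3\pi_n(x_0)-d_{n+1}(x_0,\cdot))_+$. By \eqref{eq:dn}, $g$ vanishes where $d(x_0,\cdot)\ge s_n$, so $0\le g\le e^5\pi_n\le e^5\pi_k$ everywhere for $k\le n$. With \eqref{eq:osc} this shows that $e^{-7}g\in\mathcal F$. Since $g(x_0)\ge(e^3-e^2)\pi_n(x_0)$, the lower bound in \eqref{eq:dprime} follows. Taking instead $j=0$ and $g_0=d(x_0,\cdot)$ gives $d'\ge e^{-5}(d-2e^2)$.

Finally, let $\Pi(x,r)=\pi_n(x)$ for $s_{n+1}<r\le s_n$, and $\Pi(x,r)=r$ for $r>1$. We have shown that $d'(x,y)$ is comparable to $\Pi(x,d(x,y))$, with constants depending only on $\eta$. The function $\Pi(x,\cdot)$ is non-decreasing, and $2\le\Pi(x,L^2r)/\Pi(x,r)\le\max\{L,1/\eta\}^2$. This gives quasisymmetry.
\end{proof}

Now let $(D,d)$ be a planar length space. Write $\Phi(y,s)\in(0,\infty]$ for the Euclidean diameter of the closed $d$-ball of radius $s$ about $y$.

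\begin{definition}\label{def:regular}
Let $A>0$. An integer $j$ is an \textbf{$A$-regular level} at $x\in D\cap\CC$, \textbf{with radius $r$}, if $\overline B(x,4r)\subset D$ and
\begin{enumerate}[(i)]
\item both $d(x,\partial B(x,r))$ and $d(\partial B(x,2r),\partial B(x,3r))$ are at least $e^{-j-A}$;
\item some continuum in $D\cap\CC$ of $d$-diameter at most $e^{-j+A}$ contains $x$ and surrounds $B(x,4r)$.
\end{enumerate}
\end{definition}

No bound on the $d$-diameter of $B(x,r)$ itself is required. Suppose that $L=e^\ell$, where $\ell$ and $m$ are integers with
\begin{equation}\label{eq:params}
\ell\ge20m,\qquad e^{m-A}\ge4M.
\end{equation}
For each $k\ge1$ define three \emph{windows}
\[
I_k^1=(k-1)\ell+[m,2m],\qquad I_k^2=(k-1)\ell+[4m,5m],\qquad I_k^3=k\ell-[m,2m].
\]

\begin{proposition}\label{prop:weights}
Assume \eqref{eq:params}. On any planar length space there are admissible functions $\varphi_k$ with the following properties.
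\begin{enumerate}[(i)]
\item If $\Phi(y,s_{k-1})<\infty$, then $\varphi_k(y)\ge\Phi(y,s_k)/\Phi(y,s_{k-1})$.
\item Suppose that for $i=1,2,3$ some $j_i\in I_k^i$ is $A$-regular at $x$ with radius $r^{(i)}$. Then the function $\rho_k$ of Prop.~\ref{prop:deform} satisfies $\rho_k(x)\le\max\{\eta,r^{(3)}/r^{(2)}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $k$ and write $s=s_{k-1}$. Call a disc $B$ \emph{wide} if $\overline{3B}\subset D$ and $d(\partial(2B),\partial(3B))\ge e^{-3m}s$. Call $y$ \emph{anchored} if it lies in a wide disc $B_y$ and in a continuum $\Gamma_y\subset D\cap\CC$, of $d$-diameter less than $s/2$, that surrounds $2B_y$. Set $\varphi_k(y)=1$ if $y$ is not anchored, and otherwise
\[
\varphi_k(y)=\min\Big\{1,\ \sup\Big\{\frac{\Phi(y,600s_k)}{\rad B}:B\text{ wide},\ y\in\overline{2B}\Big\}\Big\}.
\]
For anchored $y$ we have $\Phi(y,s)\ge\rad B_y$, which gives (i).

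To check admissibility, take a path from $x$ to $y$ with $d(x,y)\ge s$, divided into subpaths $P_i$ of length at most $600s_k$. We may assume that $x$ and $y$ are anchored. Then $\Gamma_x$ and $\Gamma_y$ are disjoint. If $y\in2B_x$, then $\Gamma_y$ lies in a bounded component of $\CC\setminus\Gamma_x$, and so $\max_{w\in\Gamma_y}|w|<\max_{w\in\Gamma_x}|w|$. Hence we cannot have both $y\in2B_x$ and $x\in2B_y$; say $y\notin2B_x$. The path then travels from $B_x$ to $\partial(2B_x)$, so the Euclidean diameters of the $P_i$ that meet $\overline{2B_x}$ add up to at least $\rad B_x$. If $y_i\in P_i\cap\overline{2B_x}$, the Euclidean diameter of $P_i$ is at most $\Phi(y_i,600s_k)$. Thus $\sum_i\varphi_k(y_i)\ge1$.

For (ii), let $d(x,y)<Ms_k$ and join $x$ to $y$ by a path $P$ of length less than $Ms_k$. By \eqref{eq:params}, $Ms_k\le e^{-19m}s/4$ and $e^{-j_i-A}\ge4Ms_k$ for each $i$. So $P\subset B(x,r^{(1)})$, and $\Phi(y,600s_k)\le2r^{(3)}$. Let $\Gamma^{(i)}$ be the continuum for the level $j_i$. The disc $B(x,r^{(1)})$ is wide, and $\Gamma^{(1)}\cup P$ has $d$-diameter at most $e^{A-m}s+Ms_k<s/2$. Therefore $y$ is anchored.

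Now let $B$ be any wide disc with $y\in\overline{2B}$. The continuum $\Gamma^{(2)}\cup P$ contains $y$ and has $d$-diameter at most $e^{A-4m}s+Ms_k<e^{-3m}s$, so it lies in $3B$. As it surrounds $B(x,4r^{(2)})$, we get $\rad B\ge r^{(2)}$. Hence $\varphi_k(y)\le2r^{(3)}/r^{(2)}$, and (ii) follows from \eqref{eq:rho}.
\end{proof}

The passage to Hilbert space combines known results with Assouad's method \cite{assouad} (cf.~\cite{ns}).

\begin{proposition}\label{prop:hilbert}
Let $(D,d)$ be a planar length space, let $d'$ be quasisymmetrically equivalent to $d$, and let $\theta\in(0,1)$. Then $(D,(d')^\theta)$ has a bi-Lipschitz embedding into Hilbert space.
\end{proposition}

\begin{proof}
Given a finite subset of $D$, join each pair of its points by a path of length at most twice their distance. The union of the paths is compact and has finite length, so it is not the whole sphere. With its internal metric it is geodesic, by the Arzel\`a--Ascoli theorem. By \cite{jl}, the finite subsets of $(D,d)$ therefore have Nagata dimension at most two with a uniform constant. By compactness of the space of colourings, $(D,d)$ has Nagata dimension at most two. Hence so does $(D,d')$, say with constant $c$.

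For $s>0$, colour $(D,d')$ accordingly, and let $Z$ range over the classes of points joined by monochromatic $s$-chains. Set $F_s(x)=((s/2-d'(x,Z))_+)_Z$. At most three coordinates are non-zero, so $\|F_s(x)-F_s(y)\|_2\le\sqrt6\min\{s,d'(x,y)\}$. This norm is at least $s/2$ if $d'(x,y)\ge(c+1)s$. Summing geometric series shows that $x\mapsto\bigoplus_{s\in2^\Z}s^{\theta-1}(F_s(x)-F_s(x_0))$, for a fixed $x_0$, is the required embedding.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Until the last paragraph of this section, $h$ is a whole-plane GFF. We first describe distances at each Euclidean scale in terms of a random walk. We then show that most levels are regular at every point, and finally bound the Hausdorff measure of the deformed metric by a first moment computation. Times are integers unless stated otherwise.

Fix a closed disc $V$. For $t\ge0$ let $\Lambda_t$ be a maximal $e^{-t}/10$-separated subset of $V$, so that $\#\Lambda_t\le Ce^{2t}$.

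\subsection{The radial walk}

For real $t\ge0$ set
\[
S_t(z)=\xi\big(h_{e^{-t}}(z)-h_1(z)-Qt\big).
\]
Let $R$ be $\xi$ times a standard Brownian motion, and put $\nu=Q/\xi$ and $\kappa=\nu+1$. On $[0,t]$, the law of $S=S(z)$ has density $\exp(-\nu R_t-Q^2t/2)$ with respect to that of $R$. Since $Q\ge2$, every non-negative functional $F$ of the path on $[0,t]$ satisfies
\begin{equation}\label{eq:tilt}
e^{2t}\,\E F(S)\le\E\big[e^{-\nu R_t}F(R)\big].
\end{equation}
For $a,y\ge0$, let $\mathcal N(a,y)$ be the number of times $t\ge0$ such that $\max_{u\le t}R_u\le a$ and $R_t\ge a-y$. From any such time, $R$ has probability at least $c$ of being above $a$ after $\lceil(1+y)^2\rceil$ further steps. By the Markov property,
\begin{equation}\label{eq:occupation}
\p[\mathcal N(a,y)\ge n]\le Ce^{-cn/(1+y)^2}.
\end{equation}
Say that $S$ is \textbf{$a$-confined} on $[u,v]$ if $\max_{u\le t\le v}S_t-S_u\le a$ and $S_v-S_u\ge-a$. The last two displays give
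\begin{equation}\label{eq:green}
\sum_{t\ge0}e^{2t}\,\p[S\text{ is $a$-confined on }[0,t]]\le e^{\nu a}\,\E\mathcal N(a,2a)\le Ce^{\kappa a},
\end{equation}
with $C$ depending only on $\gamma$.

Sharper forms of the next bound are known on lattices \cite{dg_crit}; we prove the version we need.

\begin{lemma}\label{lem:barrier}
Almost surely, $\sup\{S_t(z):z\in V,\ t=0,1,2,\dots\}<\infty$.
\end{lemma}

\begin{proof}
Fix $a>a_0>0$ and suppose that $\sup_V|\xi h_1|\le a_0$. Suppose also that there is a first time $t+1$ at which $S_{t+1}(w)+\xi h_1(w)>a$ for some $w\in V$. Choose $z\in\Lambda_t$ within $e^{-t}/10$ of $w$. Then $\max_{u\le t}S_u(z)\le a+a_0$ and $S_t(z)+Z\ge a-a_0$, where
\[
Z=\xi\sup_{|w-z|\le e^{-t}/10}\big(h_{e^{-t-1}}(w)-h_{e^{-t}}(z)\big).
\]
For fixed $z$ and $t$, the variable $Z$ is determined by the lateral part about $z$ and the increments of $S(z)$ after time $t$. So it is independent of $S(z)|_{[0,t]}$. Its law does not depend on $z$ or $t$, and has Gaussian tails by Fernique's theorem. Sum over $z$, $t$ and the integer part $y$ of $a+a_0-S_t(z)$. By \eqref{eq:tilt} and \eqref{eq:occupation}, the situation described has probability at most
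\[
C\sum_{y\ge0}e^{-\nu(a+a_0-y-1)}(2+y)^2\,\p[Z\ge y-2a_0].
\]
This tends to $0$ as $a\to\infty$. Now let $a_0\to\infty$.
\end{proof}

Set $r_t=e^{5-t}$ and $U_t(z)=\A_{e^{-t},e^{10-t}}(z)$. A \textbf{frame} at $(z,t)$ is a continuum in $U_t(z)$ that contains a path from $\partial B(z,r_t/10)$ to $\partial B(z,30r_t)$ and a loop in $\A_{10r_t,20r_t}(z)$ winding around $z$. A frame at $(z,t)$ meets every frame at $(z,t+1)$, and every frame at $(z',t)$ with $|z-z'|\le r_t$. For a length metric $d$, define
\begin{align*}
a_t(z;d)&=\inf\{d(u,\partial B(u,r_t/50)):r_t/20\le|u-z|\le20r_t\},\\
b_t(z;d)&=\inf\{\diam(\Gamma;d(\cdot,\cdot;U_t(z))):\Gamma\text{ a frame at }(z,t)\}.
\end{align*}
Both depend only on the internal metric in $U_t(z)$. The first is at least the smallest of the distances across finitely many fixed small annuli, and a frame can be assembled from crossings of finitely many fixed thin rectangles. So \eqref{eq:moments} shows that $1/a_t(z;\fd_h)$ and $b_t(z;\fd_h)$ have moments of all positive orders.

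Let $\fd^\dagger$ be the metric on $\CC\setminus\{z\}$ obtained by weighting $\fd_h$-length at $w$ by $e^{-\xi h_{|w-z|}(z)}|w-z|^{-\xi Q}$. For $t\in\Z$ put
\[
Y_t^\dagger(z)=1+\log\max\{1,\ 1/a_t(z;\fd^\dagger),\ b_t(z;\fd^\dagger)\}.
\]
By Weyl scaling and locality, $Y_t^\dagger(z)$ is determined by the lateral part on $U_t(z)$. In particular, the sequence $Y^\dagger(z)$ is independent of $S(z)$. By the coordinate change rule it is stationary, with a law that does not depend on $z$. All exponential moments of $Y^\dagger_t$ are finite, by the preceding paragraph, H\"older's inequality and the Gaussian tails of the maximum of Brownian motion. No point lies in more than ten of the annuli $U_t(z)$, so Lemma~\ref{lem:dec} gives
\begin{equation}\label{eq:lateral}
\E\exp\Big(K\sum_{t\in I}Y_t^\dagger\Big)\le C_K^{\#I}\qquad\text{for all }K\ge1\text{ and finite }I\subset\Z.
\end{equation}
For $t\ge0$ set
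\[
Y_t(z)=Y_t^\dagger(z)+\max\{|S_u(z)-S_t(z)|:u\in\R,\ (t-10)_+\le u\le t\}.
\]
On $\partial B(z,e^{-u})$, the density of $\fd_h$-length with respect to $\fd^\dagger$-length is $e^{\xi h_1(z)+S_u(z)}$. Thus for $t\ge10$,
\begin{equation}\label{eq:ab}
a_t(z;\fd_h)\ge e^{\xi h_1(z)+S_t(z)-Y_t(z)},\qquad b_t(z;\fd_h)<e^{\xi h_1(z)+S_t(z)+Y_t(z)}.
\end{equation}

\subsection{Most levels are regular}

A \textbf{site} is a pair $(z,T)$ with $T\ge0$ and $z\in\Lambda_T$. Its \textbf{depth} is $-S_T(z)$. An integer $j$ is \textbf{$A$-tame} for this site, \textbf{with time} $t\in[0,T]$, if
\begin{equation}\label{eq:tame}
S_t(z)-Y_t(z)\ge-j-A\qquad\text{and}\qquad\sum_{u=t}^Te^{S_u(z)+Y_u(z)}\le e^{-j+A}.
\end{equation}

\begin{proposition}\label{prop:tame}
For each $\delta\in(0,1)$ there is $A=A(\gamma,\delta)$ such that the following holds almost surely. Only finitely many sites have depth below any given bound. For all but finitely many sites $(z,T)$, we have $Y_T(z)\le\delta|S_T(z)|$, and at most $\delta|S_T(z)|$ of the integers in $[1,|S_T(z)|]$ fail to be $A$-tame.
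\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:green} and Lemma~\ref{lem:barrier}. For the second, we begin by studying the process obtained after removing the drift and reversing time.

Take $R$ independent of the sequence $Y^\dagger$. For $u\ge0$, let $O_u$ be the maximum of $|R_{u+v}-R_u|$ over real $v\in[0,10]$, and let $W_u=Y^\dagger_{-u}+O_u$. Set $\theta_0=0$, and let $\theta_{i+1}$ be the first integer $u>\theta_i$ with $R_u\ge R_{\theta_i}+1$. Put
\[
H_i=R_{\theta_i},\qquad\zeta_i=\log\sum_{\theta_i\le u<\theta_{i+1}}e^{R_u-H_i+W_u}.
\]
The first and last terms of the sum show that
\begin{equation}\label{eq:zeta}
\zeta_i\ge W_{\theta_i}\qquad\text{and}\qquad\zeta_i\ge H_{i+1}-H_i\ge1.
\end{equation}

\emph{Step 1: exponential moments.} We claim that for each $K\ge1$ and each finite set $I$,
\begin{equation}\label{eq:zetamoments}
\E\exp\Big(K\sum_{i\in I}\zeta_i\Big)\le C_K^{\#I}.
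\end{equation}
Let $Z_i=\sum_{\theta_i\le u<\theta_{i+1}}e^{R_u-H_i+O_u}$. Then $e^{\zeta_i}/Z_i$ is an average of the variables $\exp(Y^\dagger_{-u})$, $\theta_i\le u<\theta_{i+1}$, with weights determined by $R$. Apply Jensen's inequality to each average, expand the product over $i$, and use \eqref{eq:lateral} conditionally on $R$. This bounds the left side of \eqref{eq:zetamoments} by $C_K^{\#I}\,\E\prod_{i\in I}Z_i^K$.

The increments of $R$ over the real intervals $[\theta_i,\theta_{i+1}]$ are i.i.d.\ paths of duration at least $1$, and $Z_i$ is a function of those with indices $i,\dots,i+9$. By H\"older's inequality over the residue classes modulo $10$, it suffices to show that $Z_0$ has all moments. For $y=0,1,\dots$, the number of visits of $R$ to $[-y,1-y)$ before $\theta_1$ is at most $\mathcal N(1,y+1)$. The $n$th visit is a stopping time, and the value of $O$ at that time is independent of the past. By Minkowski's inequality and \eqref{eq:occupation},
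\[
\|Z_0\|_K\le\|e^{O_0}\|_K\sum_{y\ge0}e^{1-y}\sum_{n\ge1}\p[\mathcal N(1,y+1)\ge n]^{1/K}<\infty.
\]
This proves \eqref{eq:zetamoments}.

Let $\Xi_N=\sum_{i=0}^N\zeta_i\mathbf 1\{\zeta_i>A_0\}$. If $\Xi_N>\delta N/4$, then some $I\subseteq\{0,\dots,N\}$ satisfies $\sum_{i\in I}\zeta_i\ge A_0\#I/2+\delta N/8$. Choose $K$ with $K\delta/8\ge2\kappa+1$, and then $A_0\ge1$ with $e^{KA_0/2}\ge C_K$. Markov's inequality and a union bound over $I$ give
\begin{equation}\label{eq:Xi}
\p[\Xi_N>\delta N/4]\le2^{N+1}e^{-K\delta N/8}\le2e^{-2\kappa N}.
\end{equation}
We take $A=4A_0$.

\emph{Step 2: exceptional heights.} Call a real number $y\ge0$ \emph{exceptional} if $H_i\le y<H_i+2(\zeta_i-A_0)$ for some $i$. Since $H_i\ge i$, any translate of $\Z$ has at most $2\Xi_N$ exceptional points in $[0,N]$.

Suppose that $y$ is not exceptional and that $H_i\le y<H_{i+1}$. Then $\zeta_{i'}\le A_0+(y-H_{i'})/2$ for all $i'\le i$. Taking $i'=i$ and using \eqref{eq:zeta} gives $\zeta_i\le2A_0$. Consequently
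\begin{equation}\label{eq:reversed}
R_{\theta_i}-W_{\theta_i}\ge y-A,\qquad\sum_{u\le\theta_i}e^{R_u+W_u}\le e^{y+A_0}\sum_{i'\le i}e^{-(y-H_{i'})/2}\le e^{y+A}.
\end{equation}
Moreover $R_u\le y$ for all $u\le\theta_i$, so $\theta_i<T$ whenever $R_T>y$.

\emph{Step 3: counting sites.} For large $N$, we count the sites that violate the conclusion, have depth in $[N-1,N]$, and satisfy $\max_{u\le T}S_u(z)\le N$. By \eqref{eq:tilt} and the independence of $S$ and $Y^\dagger$, the expected number with a given $T$ is at most $Ce^{\nu N}$ times the probability of the same event for a driftless $S$. For driftless $S$, time reversal and stationarity give a coupling in which
\[
R_u=S_{T-u}-S_T\quad\text{and}\quad W_u\ge Y_{T-u}\qquad(0\le u\le T).
\]
The depth is now $R_T$, and the conditions on $S$ imply that $T$ is one of the times counted by $\mathcal N(2N,2N)$.

By \eqref{eq:reversed}, an integer $j\in[1,R_T]$ is $A$-tame, with time $T-\theta_i$, unless $y=R_T-j$ is exceptional. Also $Y_T\le\zeta_0\le\max\{A_0,\Xi_N\}$. So a violation forces $\Xi_N>\delta N/4$, an event that does not depend on $T$. Sum over $T$. By the Cauchy--Schwarz inequality, \eqref{eq:occupation} and \eqref{eq:Xi}, the expected count is at most
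\[
Ce^{\nu N}\,\E\big[\mathcal N(2N,2N)\mathbf 1\{\Xi_N>\delta N/4\}\big]\le CN^2e^{-N}.
\]
This is summable in $N$. Lemma~\ref{lem:barrier} and the first assertion complete the proof.
\end{proof}

We now pass from sites to arbitrary points. Let $\delta<1/100$, and fix a realization for which Lemma~\ref{lem:barrier} and Prop.~\ref{prop:tame} hold. Let $x_0$ be an interior point of $V$. Let $(D,d)$ be any planar length space whose metric coincides near $x_0$ with $e^{\xi f}\cdot\fd_h$ for some continuous $f$, and let $j_0$ be an integer nearest to $\xi(h_1(x_0)+f(x_0))$.

By \eqref{eq:ab} and continuity, there are a closed disc $V_0\subset V$ centred at $x_0$ and a time $t_0\ge10$ with the following property. If $t\ge t_0$ and $z$ is within $r_t$ of $V_0$, then $B(z,e^{10-t})\subset D$, and we can fix a frame $\Gamma_t(z)$ at $(z,t)$ so that
\begin{equation}\label{eq:local}
a_t(z;d)\ge e^{j_0-1+S_t(z)-Y_t(z)},\qquad\diam(\Gamma_t(z);d)\le e^{j_0+1+S_t(z)+Y_t(z)}.
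\end{equation}
Below, the meaning of ``large $N$'' and the constants in $O(\cdot)$ may depend on all these choices, but not on the point $x\in V_0$.

For $x\in V_0$ and $t\ge t_0$, let $\alpha_t(x)=d(\partial B(x,2r_t),\partial B(x,3r_t))$. If $|x-z|\le e^{-t}/10$, then
\begin{equation}\label{eq:alpha}
\min\{\alpha_t(x),\ \alpha_{t+1}(x),\ d(x,\partial B(x,r_t))\}\ge a_t(z;d),\qquad\alpha_t(x)\le\diam(\Gamma_t(z);d).
\end{equation}
Let $T_N(x)$ be the largest $t$ with $\alpha_t(x)\ge e^{-N}$. Each $\alpha_t$ has a positive lower bound on $V_0$, and $\alpha_t\to0$ as $t\to\infty$. So $T_N$ is well defined for large $N$, is non-decreasing in $N$, and tends to infinity uniformly on $V_0$. Choose $z_N(x)\in\Lambda_{T_N(x)}$ within $e^{-T_N(x)}/10$ of $x$.

\begin{lemma}\label{lem:points}
For all large $N$ and all $x\in V_0$, the site $(z,T)=(z_N(x),T_N(x))$ has the following properties.
\begin{enumerate}[(i)]
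\item Its depth lies in $[(1-2\delta)N,(1+2\delta)N]$.
\item Every point of $\Gamma_T(z)$ is within $d$-distance $e^{-(1-7\delta)N}$ of $x$.
\item For all but at most $12\delta N$ integers $j\in[1,N]$, there is $t(j)\in[t_0,T]$ such that $j$ is $(A+2)$-regular at $x$ with radius $r_{t(j)}$, and
\begin{equation}\label{eq:tj}
-j-j_0-A\le S_{t(j)}(z)\le\max_{t(j)\le u\le T}S_u(z)\le-j-j_0+A.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For large $N$, the site is not one of the finitely many exceptions in Prop.~\ref{prop:tame}. Since $\alpha_{T+1}(x)<e^{-N}\le\alpha_T(x)$, we get from \eqref{eq:local} and \eqref{eq:alpha} that
\[
|S_T(z)+N|\le Y_T(z)+O(1)\le\delta|S_T(z)|+O(1).
\]
This gives (i), and then $\diam(\Gamma_T(z);d)\le e^{-(1-4\delta)N}$. Note also that any tame integer $i\ge\delta N$ has time at least $t_0$, because $S_u(\cdot)$ is bounded on $V$ for $u\le t_0$.

For (ii), let $(z',T')=(z_{2N}(x),T_{2N}(x))$. By (i) for $2N$, at most $3\delta N$ integers in $[1,N]$ are not tame for $(z',T')$. Choose a tame integer $i\in[(1-6\delta)N,(1-\delta)N]$, with time $t$. Then $\alpha_t(x)\ge a_t(z';d)\ge e^{-i-O(1)}\ge e^{-N}$, so $t\le T\le T'$. The union of the frames $\Gamma_u(z')$, $T\le u\le T'$, is connected and meets $\Gamma_T(z)$. By \eqref{eq:tame} and \eqref{eq:local}, its $d$-diameter is $O(e^{-i})$. Therefore
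\[
\diam\big(\Gamma_T(z)\cup\Gamma_{T'}(z');d\big)=O\big(e^{-(1-6\delta)N}\big).
\]
Sum this estimate over $N,2N,4N,\dots$. The corresponding frames shrink to $x$, so (ii) follows.

For (iii), let $i\in[\delta N,(1-8\delta)N]$ be tame for $(z,T)$ with time $t$, and put $j=i-j_0$ and $t(j)=t$. At most $2\delta N$ integers in this range are not tame, so we obtain all but $12\delta N$ of the integers $j\in[1,N]$. The bounds \eqref{eq:tj} follow from \eqref{eq:tame}, and Definition~\ref{def:regular}(i) follows from \eqref{eq:local} and \eqref{eq:alpha}. Finally, join $x$ to $\bigcup_{u=t}^T\Gamma_u(z)$ by a path of length at most $2e^{-(1-7\delta)N}$. The resulting continuum surrounds $B(x,4r_t)$, and its $d$-diameter is at most $e^{-j+A+1}+2e^{-(1-7\delta)N}\le e^{-j+A+2}$.
\end{proof}

\subsection{Dimensions in the deformed metric}

Given $\ve$, we choose the parameters in the following order. Take $\beta\in(0,1]$ with $\E e^{-\beta S_1}\le e^{\ve/2}$, and an integer $q\ge20$ with $\beta q/4\ge13\kappa+1$. Let $\delta=1/(100q^2)$, and let $A$ be given by Prop.~\ref{prop:tame}. For a large integer $m$, set
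\[
\ell=qm,\qquad L=e^\ell,\qquad\eta=e^{-(\kappa+1)\ell/\ve}.
\]
Since $M$ grows linearly in $m$, condition \eqref{eq:params} holds with $A+2$ in place of $A$ once $m$ is large. We also require $m>2A$, and will impose two more lower bounds on $m$ that depend only on $\gamma$ and $\ve$. Props.~\ref{prop:weights} and \ref{prop:deform} now assign a metric $d'$ to every planar length space $(D,d)$. This is the rule in Theorem~\ref{thm:upper}.

Let $X\subseteq V$ be deterministic. Take $\Delta=2$ if $\dim X=2$, and any $\Delta\in(\dim X,2)$ otherwise. Put $p=\Delta+\ve$. We will show that almost surely, for every $(D,d)$ and $V_0$ as above,
\begin{equation}\label{eq:goal}
\dim(X\cap V_0,d')\le p.
\end{equation}

If $\Delta<2$, then $X$ has zero $\Delta$-dimensional Hausdorff measure. So there are families $\mathcal D_v$ of at most $e^{\Delta v}$ discs of radius $e^{-v}$, for $v\in\N$, such that each point of $X$ is covered by $\mathcal D_v$ for infinitely many $v$. For $\tau\le T$, let $\Lambda_{\tau,T}$ consist of those $z\in\Lambda_T$ that lie in $2B$ for some $B\in\mathcal D_v$ with $\tau\le v\le T$. If $\Delta=2$, let $\Lambda_{\tau,T}=\Lambda_T$. In either case, summing a geometric series in the first,
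\begin{equation}\label{eq:count}
\#\Lambda_{\tau,T}\le C_{V,\Delta}\,e^{\Delta\tau+2(T-\tau)}.
\end{equation}

\emph{Step 1: a first moment.} For large $N$ let $n=\lfloor(1-8\delta)N/\ell\rfloor$. A \textbf{record} of order $N$ consists of
\begin{itemize}
\item integers $1\le k_1<\dots<k_g\le n$, with $g\ge(1-1/q)n$;
\item times $0\le\sigma_1\le\tau_1\le\dots\le\sigma_g\le\tau_g\le T$;
\item a point $z\in\Lambda_{\tau_g,T}$.
\end{itemize}
Its \emph{weight} is $\prod_{i=1}^g\max\{\eta,e^{-(\tau_i-\sigma_i)}\}$. Put $k_0=\tau_0=0$, $k_{g+1}=n+1$ and $\sigma_{g+1}=T$, and define
\[
c_i=(k_{i+1}-k_i-1)\ell+\begin{cases}8m&\text{if }0<i<g,\\2nm&\text{if }i\in\{0,g\}.\end{cases}
\]
Then $\sum_ic_i\le13nm$. The record is \textbf{realized} if $S(z)$ is $c_i$-confined on $[\tau_i,\sigma_{i+1}]$ for $0\le i\le g$, and is $\ell$-confined on $[\sigma_i,\tau_i]$, with $S_{\tau_i}(z)-S_{\sigma_i}(z)\le-\ell/2$, for $1\le i\le g$. Let $\Sigma_N$ be the sum of the $p$th powers of the weights of the realized records of order $N$.

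By \eqref{eq:count}, the number of choices of $z$ is at most
\[
C_{V,\Delta}\prod_{i=1}^ge^{\Delta(\tau_i-\sigma_i)}\prod_{i=0}^ge^{2(\sigma_{i+1}-\tau_i)}.
\]
Since $S$ has independent increments, the resulting bound on $\E\Sigma_N$ factorizes over the intervals once $k_1,\dots,k_g$ are fixed. By \eqref{eq:green}, summing over the length of $[\tau_i,\sigma_{i+1}]$ contributes at most $Ce^{\kappa c_i}$. Summing over the length of $[\sigma_i,\tau_i]$ contributes at most
\[
C\eta^pe^{\kappa\ell}+\sum_{t\ge0}e^{(\Delta-p)t}\,\p[S_t\le-\ell/2]\le Ce^{-\ell}+e^{-\beta\ell/2}\sum_{t\ge0}e^{-\ve t/2}\le Ce^{-\beta\ell/2}.
\]
Here $C\ge1$ depends only on $\gamma$ and $\ve$, and not on $m$. There are at most $2^n$ choices of the $k_i$, and $g\ge n/2$, so
\[
\E\Sigma_N\le C_{V,\Delta}\,2^nC^{2n+1}e^{13\kappa nm-\beta n\ell/4}\le C_{V,\Delta}\,C\,(2C^2e^{-m})^n.
\]
We take $m$ so large that $2C^2e^{-m}\le1/2$. Then $\sum_N\Sigma_N<\infty$ almost surely.

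\emph{Step 2: points give realized records.} Let $x\in V_0$, let $N$ be large, and let $(z,T)=(z_N(x),T_N(x))$. We have $N\le(1+10\delta)n\ell$, and so $(1+2\delta)N\le n\ell+nm$.

Let $k_1<\dots<k_g$ be those $k\le n$ for which each of $I_k^1,I_k^2,I_k^3$ contains a level as in Lemma~\ref{lem:points}(iii). Every other $k\le n$ accounts for at least $m$ excluded levels, so $n-g\le12\delta N/m\le n/q$. Choose such levels in $I^2_{k_i}$ and $I^3_{k_i}$, and let $\sigma_i$ and $\tau_i$ be their times $t(\cdot)$.

Suppose that $j<j'$ are two of the chosen levels. Then $j'-j\ge5m>2A$, so \eqref{eq:tj} forces $t(j)<t(j')$. It also shows that $S_{t(j)}-S_{t(j')}$ is within $m$ of $j'-j$, and that $S\le S_{t(j)}+m$ on $[t(j),T]$. The drop of $S$ across $[\sigma_i,\tau_i]$ thus lies in $[\ell-8m,\ell-4m]\subset[\ell/2,\ell]$, and for $0<i<g$ the drop across $[\tau_i,\sigma_{i+1}]$ is at most $c_i$. On $[0,\sigma_1]$ the drop is at most $(k_1-1)\ell+O(1)$, and the maximum is $O(1)$ by Lemma~\ref{lem:barrier}. On $[\tau_g,T]$ the drop is at most $(n-k_g)\ell+nm+O(1)$, by Lemma~\ref{lem:points}(i). Hence all the conditions on $S(z)$ in Step 1 hold.

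If $x\in X$, then also $z\in\Lambda_{\tau_g,T}$ for infinitely many $N$. This is trivial for $\Delta=2$. Otherwise, take a large $v$ such that $\mathcal D_v$ covers $x$, and choose $N$ with $T_{N-1}(x)<v\le T_N(x)$. Then $N\to\infty$ as $v\to\infty$. By regularity, $\alpha_{\tau_g}(x)\ge e^{-n\ell-A-2}\ge e^{-(N-1)}$. Thus $\tau_g<v\le T$, and so $z\in\Lambda_{\tau_g,T}$.

\emph{Step 3: the cover.} For each realized record of large order $N$, consider the set of $x\in X\cap V_0$ that give rise to it in Step 2. By Lemma~\ref{lem:points}(ii), this set has $d$-diameter at most $2e^{-(1-7\delta)N}\le s_n$. At each of its points, Prop.~\ref{prop:weights}(ii) gives $\rho_{k_i}\le\max\{\eta,e^{-(\tau_i-\sigma_i)}\}$. By \eqref{eq:dprime}, its $d'$-diameter is therefore at most the weight of the record. For every $N_0$, the sets of order at least $N_0$ cover $X\cap V_0$, and the $p$th powers of their $d'$-diameters add up to at most $\sum_{N\ge N_0}\Sigma_N$. Letting $N_0\to\infty$ proves \eqref{eq:goal}. Letting $\Delta\downarrow\dim X$ along a sequence if $\dim X<2$, we obtain $\dim(X\cap V_0,d')\le\dim X+\ve$.

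\emph{Step 4: the lower bound.} For some $k_0$, the function $\Phi(\cdot,s_{k_0})$ is bounded on $V_0$. By \eqref{eq:rho} and Prop.~\ref{prop:weights}(i), it follows that $\pi_n(x)\ge c2^{-n}\Phi(x,s_n)$ for $x\in V_0$ and $n\ge k_0$. If $x,y\in V_0$ and $s_{n+1}<d(x,y)\le s_n$ for such an $n$, then \eqref{eq:dprime} and the H\"older estimate give
\[
d'(x,y)\ge e^{-7}\eta\,\pi_n(x)\ge c2^{-n}|x-y|\ge c\,d(x,y)^{1/\ell}|x-y|\ge c|x-y|^{1+1/(\chi\ell)}.
\]
Taking $m$ so large that $2/(\chi\ell)\le\ve$, we get $\dim(X\cap V_0,d')\ge\dim(X\cap V_0)-\ve$.

Finally, consider an arbitrary $\gamma$-LQG surface and a deterministic set $X\subseteq D$. Apply the above to $X\cap V$, for $V=\overline B(0,k)$ and all $k\in\N$; the parameters of the rule do not depend on $V$ or $X$. By the observation after Definition~\ref{def:surface}, almost surely all but finitely many points of $D$ have a neighbourhood $V_0$ on which both dimension bounds hold for $\fd'$. Countably many of these neighbourhoods cover all but finitely many points of $D$, and Theorem~\ref{thm:upper} follows.\qed

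\section{Proofs of Theorems \ref{thm:lower} and \ref{thm:main}}

It suffices to prove Theorem~\ref{thm:lower} for the whole-plane GFF $h$. Indeed, on a small enough open set, $e^{\xi f}\cdot\fd_h$ is within a factor $2$ of a constant multiple of $\fd_h$, so passing between the two only replaces $\Psi$ by $\Psi(4\,\cdot)$. For a disc $B$ and a metric $d$, write
\[
\wid(B;d)=d(\partial B,\partial(2B)).
\]
We abbreviate $\diam(E;\fd_h(\cdot,\cdot;U))$ to $\diam_UE$.

\subsection{Stars at all scales}

We construct stars by adding a smooth function to the field, as in \cite{hughes}. It is essential that the constant in the next lemma does not depend on the number of arms.

\begin{lemma}\label{lem:star}
There is $K_0=K_0(\gamma)\ge1$ with the following property. For each $N\in\N$ there are discs $B_1,\dots,B_N$, with the $4B_i$ disjoint and contained in $B(0,1/2)$, such that with positive probability
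\begin{equation}\label{eq:star}
\diam_{B(0,2)}\overline B(0,1)\le K_0\min_i\wid(B_i;\fd_h).
\end{equation}
\end{lemma}

\begin{proof}
Choose $K$ so that the event $\diam_{4B}\overline{3B}\le K\wid(B;\fd_h)$, whose probability does not depend on $B$, has probability at least $1/2$. Take $2N$ discs $B$ with the sets $\overline{4B}$ disjoint and contained in $B(0,1/2)$. With positive probability the event holds for at least $N$ of them. Hence there are deterministic discs $B_1,\dots,B_N$ among them, and deterministic reals $c_i$, such that with positive probability the event holds for each $B_i$ and $1\le e^{\xi c_i}\wid(B_i;\fd_h)\le2$ for each $i$.

The compact set $F=\overline B(0,1)\setminus\bigcup_i3B_i$ lies in the connected open set $W=B(0,2)\setminus\bigcup_i\overline{\frac52B_i}$. So there is a deterministic $c_0\le\min_ic_i$ such that, with positive probability, we also have $e^{\xi c_0}\diam_WF\le1$. Take $f\in C_c^\infty(\CC)$ with $f=c_0$ on $W$, $f=c_i$ on $2B_i$ and $f\le c_i$ on $4B_i$. On the event just described, Weyl scaling shows that for $\fd_{h+f}$ every $B_i$ has width at least $1$, while the diameter in \eqref{eq:star} is at most $4K+1$. The laws of $h$ and $h+f$ are equivalent modulo additive constant, so we can take $K_0=4K+1$.
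\end{proof}

Fix $N$, and let $p_0>0$ be the probability of \eqref{eq:star}. Call a disc $H=B(z,r)$ a \textbf{star} if \eqref{eq:star} holds with all the sets replaced by their images under $w\mapsto z+rw$. The discs $z+rB_i$ are its \textbf{tips}.

We need discs that contain many stars, whose tips again contain many stars, and so on. The definition uses parameters $J$, $\ve_0$, $K_1\ge1$, $i_0\ge2$ and $\omega_2,\omega_3,\ldots\in(0,1]$, to be chosen below. It also uses two fixed configurations, which we transport to other discs by translation and dilation. For a disc $E=B(z,r)$, we fix $J$ \emph{candidate} discs $H$ of radius $\ve_0r$, with the $2H$ disjoint and contained in $\A_{r/20,r/10}(z)$. For a disc $B$ of radius $r$ and each integer $i\ge i_0$, we fix an $e^{-2i}r/20$-net of $\overline{2B}$ with at most $Ce^{4i}$ points.

\begin{definition}
Every disc is $0$-good. A disc $E=B(z,r)$ is \textbf{$n$-fertile} if one of its candidates $H$ is a star with $n$-good tips and satisfies
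\begin{equation}\label{eq:fertile}
\diam_{\A_{r/40,2r}(z)}\overline{\A_{r/20,r}(z)}\le K_1\wid(\tfrac12H;\fd_h).
\end{equation}
A disc $B$ of radius $r$ is \textbf{$(n+1)$-good} if the following two conditions hold.
\begin{itemize}
\item[(G1)] For all $u\in\overline{3B}$ and all integers $k\ge2$, we have $\fd_h(u,\partial B(u,r/k))\ge\omega_k\diam_{4B}\overline{3B}$.
\item[(G2)] For each $i\ge i_0$ and each point $z$ of the $i$th net, $B(z,e^{-t}r)$ is $n$-fertile for some integer $t\in[i,2i]$.
\end{itemize}
A disc is \textbf{good} if it is $n$-good for every $n$, and \textbf{fertile} if it is $n$-fertile for every $n$.
\end{definition}

By induction these events decrease with $n$. Each existence statement involves finitely many choices. So a good disc satisfies (G2) with fertile discs, and a fertile disc $E$ has a candidate $H_E\subset\frac1{10}E$ that is a star with good tips and satisfies \eqref{eq:fertile}.

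\begin{lemma}\label{lem:good}
The parameters can be chosen, depending only on $\gamma$ and $N$, so that almost surely every non-empty open set contains $4B$ for some good disc $B$.
\end{lemma}

\begin{proof}
By induction, whether $B$ is $n$-good is determined by $h|_{4B}$, and whether $B(z,r)$ is $n$-fertile is determined by the restriction of $h$ to $\A_{r/40,2r}(z)$, both modulo additive constant. The probabilities do not depend on the disc. Let $\lambda$ be an exponent for which Lemma~\ref{lem:dec} applies both to disjoint discs and to annuli of this shape with overlap at most $5$.

We choose the parameters, independently of $n$, so that the bound
\begin{equation}\label{eq:induction}
\p[B\text{ is not $n$-good}]\le p_0/(2N)
\end{equation}
passes from $n$ to $n+1$. It is trivial for $n=0$. If it holds for $n$, each candidate is a star with $n$-good tips with probability at least $p_0/2$. By Lemma~\ref{lem:dec}, all $J$ candidates fail to be such stars with probability at most $(1-p_0/2)^{J/\lambda}$. Choose $J$ so that this is at most $e^{-5\lambda}/2$, and $\ve_0$ so that the candidates fit. Choose $K_1$ so that \eqref{eq:fertile} holds for all candidates with probability at least $1-e^{-5\lambda}/2$. A disc then fails to be $n$-fertile with probability at most $e^{-5\lambda}$.

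By Lemma~\ref{lem:dec} for concentric annuli, (G2) fails with probability at most $\sum_{i\ge i_0}Ce^{4i}e^{-5i}$. Choose $i_0$ so that this is at most $p_0/(4N)$. Finally choose the $\omega_k$ so small that (G1) fails with probability at most $p_0/(4N)$. This proves \eqref{eq:induction} for all $n$.

Each disc is therefore good with probability at least $1/2$. A fixed non-empty open set contains arbitrarily many disjoint discs $4B$, and by Lemma~\ref{lem:dec} the probability that none of $k$ such discs $B$ is good is at most $2^{-k/\lambda}$. Apply this to a countable base of the topology.
\end{proof}

\subsection{Gaining area}

From now on we work on the event that the conclusion of Lemma~\ref{lem:good} holds for every $N$, and the argument is deterministic. Given $\Psi$, take
\[
N=\lceil14400\,\Psi(K_0)^2\rceil.
\]
Let $O$ be a non-empty open set, and let $d'$ be a metric on $O$ such that the identity $(O,\fd_h)\to(O,d')$ is $\Psi$-quasisymmetric. Write $w(B)=\wid(B;d')$.

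\begin{proposition}\label{prop:branch}
There is $c=c(\gamma,\Psi)\in(0,1/2]$ such that every good disc $B$ with $4B\subseteq O$ has a finite family of good discs $B'$, its \emph{children}, with the following properties. The discs $4B'$ are disjoint and contained in $3B$. The sets $\overline{3B'}$ are at mutual $d'$-distance at least $c\,w(B)$. Finally,
\[
w(B')\ge c\,w(B)\quad\text{for each }B',\qquad\sum_{B'}w(B')^2\ge2w(B)^2.
\]
\end{proposition}

\begin{proof}
Let $r=\rad B$ and $w=w(B)$.

\emph{Step 1: length and area.} Let $\mathcal C$ be a finite cover of $\overline{2B}$ by discs $F\subset3B$ of radius at most $r/2$, with the discs $\frac1{10}F$ disjoint. We claim that
\begin{equation}\label{eq:area}
\sum_{F\in\mathcal C}\diam(\partial F;d')^2\ge w^2/900.
\end{equation}
Take a radial segment from $\partial B$ to $\partial(2B)$ and a minimal subfamily covering it, ordered along the segment. Consecutive discs overlap and neither contains the other, so their boundary circles meet. The first circle meets $\partial B$ and the last meets $\partial(2B)$. Hence the sum of $\diam(\partial F;d')$ over the discs that meet the segment is at least $w$. A disc $F$ meets a proportion at most $\rad F/r$ of the radial segments, so averaging gives $w\le\sum_F\diam(\partial F;d')\rad F/r$. Comparing Euclidean areas gives $\sum_F(\rad F)^2\le900r^2$. Now \eqref{eq:area} follows from the Cauchy--Schwarz inequality.

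\emph{Step 2: the stars carry a definite amount of area.} We construct a finite family $\mathcal H$ of stars $H\subset3B$ with good tips, with the discs $\frac12H$ disjoint, such that
\begin{equation}\label{eq:mass}
\mathcal A(\mathcal H):=\sum_{H\in\mathcal H}\diam(\overline H;d')^2\ge w^2/1800.
\end{equation}
Start with $\mathcal H=\emptyset$ and proceed in rounds $g=0,1,\dots$ until \eqref{eq:mass} holds. Let $i_{g+1}=2i_g+\lceil\log(1/\ve_0)\rceil$.

In round $g$, consider the fertile discs $E$ supplied by (G2) with $i=i_g$. The discs $\frac1{10}E$ cover $\overline{2B}$. Keep only those $E$ for which $\frac1{10}E$ meets $\overline{2B}\setminus\bigcup\mathcal H$. By the choice of $i_g$, the radius of $E$ is at most that of any star $H$ from an earlier round, so $\frac1{10}E$ is disjoint from $\frac12H$. By the Vitali covering lemma, there is a subfamily $\mathcal E$ that covers $\overline{2B}\setminus\bigcup\mathcal H$ and for which the discs $\frac1{10}E$ are disjoint. Step 1 applies to $\mathcal H\cup\mathcal E$. Since \eqref{eq:mass} does not yet hold, it gives
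\[
\sum_{E\in\mathcal E}\diam(\partial E;d')^2\ge w^2/1800.
\]
Add the stars $H_E$, $E\in\mathcal E$, to $\mathcal H$. The discs $\frac12H$ remain disjoint. By \eqref{eq:fertile} and \eqref{eq:diam}, we have $\diam(\partial E;d')\le2\Psi(K_1)\diam(\overline{H_E};d')$. So $\mathcal A(\mathcal H)$ increases by at least $w^2/(7200\,\Psi(K_1)^2)$, and the construction stops after at most $\lceil4\Psi(K_1)^2\rceil$ rounds. The number of rounds depends on $N$, but the constant in \eqref{eq:mass} does not.

\emph{Step 3: from stars to tips.} The children of $B$ are the tips of the stars in $\mathcal H$. They are good, and the discs $4B'$ are disjoint and lie in $3B$. If $B'$ is a tip of $H$, apply \eqref{eq:diam} with $u\in\partial B'$ and $v\in\partial(2B')$. By \eqref{eq:star}, this gives $\diam(\overline H;d')\le2\Psi(K_0)\,w(B')$. Each star has $N$ tips, so
\[
\sum_{B'}w(B')^2\ge\frac N{4\Psi(K_0)^2}\cdot\frac{w^2}{1800}\ge2w^2.
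\]
Since the number of rounds is bounded, all children have radius at least $r/k$ for an integer $k=k(\gamma,\Psi)\ge2$. By (G1) and \eqref{eq:diam}, any $u,v\in\overline{3B}$ with $|u-v|\ge r/k$ satisfy
\[
d'(u,v)\ge c\diam(\overline{3B};d')\ge c\,w,\qquad\text{where }c=\frac1{2\Psi(1/\omega_k)}.
\]
This gives both the separation of the sets $\overline{3B'}$ and the lower bound on $w(B')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Define $\delta=\delta(\gamma,\Psi)>0$ by $c^\delta=1/2$, and let $p=2+\delta$. By Prop.~\ref{prop:branch}, the children of a good disc satisfy
\[
\sum_{B'}w(B')^p\ge(c\,w(B))^\delta\sum_{B'}w(B')^2\ge w(B)^p.
\]
Take a good disc $B_*$ with $4B_*\subseteq O$ and consider the tree of its descendants. The sets $\overline{3B}$ are nested along branches, are disjoint within each generation, and have radii tending to $0$. Let $\mathcal K$ be their limit set. Define a probability measure $\mu$ on $\mathcal K$ by dividing the mass of each disc among its children in proportion to $w(B')^p$. By induction, $\mu(\overline{3B})\le(w(B)/w(B_*))^p$ for every $B$ in the tree. In particular $\mu$ has no atoms, since $w(B)\to0$ along each branch by continuity of $d'$.

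Let $F\subseteq\mathcal K$ be a Borel set with at least two points, and let $B$ be the last disc in the tree with $F\subseteq\overline{3B}$. Then $F$ meets $\overline{3B'}$ for two different children $B'$, so $\diam(F;d')\ge c\,w(B)$. Therefore
\[
\mu(F)\le\big(c\,w(B_*)\big)^{-p}\diam(F;d')^p.
\]
The mass distribution principle gives $\dim(O,d')\ge p$. Every $\Psi$-quasisymmetric image of $O$ is isometric to some such $(O,d')$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (i), and (i) implies (iii) by Theorem~\ref{thm:lower}. For the remaining implication, apply Theorem~\ref{thm:upper} with $X=D$ along a sequence $\ve\to0$. Almost surely, for every $p>2$ this gives a metric $\fd'$, quasisymmetrically equivalent to $\fd_h$, whose dimension $p'$ lies in $(1,p)$. With $\theta=p'/p$, the metric $(\fd')^\theta$ is quasisymmetrically equivalent to $\fd_h$ and has dimension $p$. By Prop.~\ref{prop:hilbert} it has a bi-Lipschitz embedding into Hilbert space, which proves (ii).
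\end{proof}

\end{document}
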